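\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\m}{\mathfrak m}
\newcommand{\D}{\mathsf D}
\newcommand{\Y}{\mathbf Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\begin{document}

\title[Sharp Non-Uniqueness in Lorentz Spaces]{Sharp Non-Uniqueness for the Euler Equations with Bounded Initial Vorticity in Lorentz Spaces}
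\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniqueness for the unforced three-dimensional Euler equations in the axisymmetric class without swirl. By a theorem of Danchin, a bounded and integrable initial vorticity $\omega_0$ determines the solution if $\omega_0/r\in L^{3,1}(\R^3)$. Bang and Cheskidov showed that if $\omega_0/r$ is only in $L^{3,q}$ with $q>1$, the vorticity can become unbounded at once. We prove that uniqueness itself fails in the same range. For every $q>1$ there is a compactly supported $\omega_0$, with $\|\omega_0\|_{L^\infty}+\|\omega_0/r\|_{L^{3,q}}$ arbitrarily small, which gives rise to a continuum of solutions, pairwise different at every positive time. All of them conserve energy, transport $\omega/r$ along their flows, and have vorticity bounded in every $L^p$, $p<\infty$.

The construction is a relay of infinitely many cells. In each cell, a family of weak vortex rings stretches a thin ring by a large factor and then compresses it again. The cross-section of the thin ring is an unstable pair of nested ellipses, so during this pulse it amplifies the perturbation received from the preceding cell. The pulses accumulate at time zero.
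\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns uniqueness for the incompressible Euler equations in $\R^3$,
\begin{equation}\label{euler}
\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0,\qquad u|_{t=0}=u_0 .
\end{equation}
In the plane, Yudovich \cite{Y63} proved that a bounded and integrable initial vorticity determines the solution. In three dimensions vorticity is stretched, and the natural place to look for an analogue is the class of axisymmetric flows without swirl. For these flows $\operatorname{curl}u=\omega(r,z,t)e_\theta$, and the relative vorticity satisfies
\begin{equation}\label{transport}
\partial_t\xi+u\cdot\nabla\xi=0,\qquad \xi:=\omega/r .
\end{equation}

\subsection{Uniqueness at the Endpoint $L^{3,1}$}
Lorentz norms of $\xi$ are conserved, and the stretching rate obeys $\|u^r/r\|_{L^\infty}\le C\|\xi\|_{L^{3,1}}$. On this basis Danchin \cite{D07} proved that data with
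\begin{equation}\label{danchin}
\omega_0\in L^{3,1}\cap L^\infty(\R^3),\qquad \omega_0/r\in L^{3,1}(\R^3)
\end{equation}
have a unique global solution whose vorticity is bounded in $L^{3,1}\cap L^\infty$ on finite time intervals.

\subsection{What Was Known Beyond the Endpoint}
All the conditions $\omega_0/r\in L^{3,q}$ scale like $\omega_0\in L^\infty$. Kim and Jeong \cite{KJ22} proved that the $L^\infty$ bound on the vorticity is not propagated when $q$ is large. Bang and Cheskidov \cite{BC26} reached every $q>1$. For their data there is no solution with bounded and integrable vorticity, although there is a global weak solution.

These theorems show that a norm is lost. They leave open whether the datum still determines the flow. Unbounded vorticity alone does not decide this, since uniqueness persists for some unbounded vorticities \cite{Y95}. Nor does the failure of \eqref{danchin} alone signal a breakdown. Compactly supported $C^{1/3}$ vorticity need not satisfy \eqref{danchin}, yet it gives a global classical solution \cite{SWZ26}. Blow-up occurs only below that exponent \cite{E21,CMZ25,S26,SWZZ26,BC26b}.

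\subsection{Main Results}
We work in a class just below Yudovich's.

\begin{definition}
A \emph{Sobolev solution} is a distributional solution $u\in C([0,1];L^2(\R^3))$ of \eqref{euler}, axisymmetric and without swirl, such that $\omega\in L^\infty(0,1;L^p(\R^3))$ for every $p\in[1,\infty)$.
\end{definition}

A Sobolev solution is bounded in $W^{1,p}$ for $2\le p<\infty$, hence in $C^\alpha$ for all $\alpha<1$. In particular it conserves energy.

\begin{theorem}[Non-uniqueness]\label{main}
Fix $q>1$ and $\varepsilon>0$. There is an axisymmetric $\omega_0$, supported in the unit ball, with
\[
\|\omega_0\|_{L^1\cap L^\infty(\R^3)}+\|\omega_0/r\|_{L^{3,q}(\R^3)}\le\varepsilon ,
\]
and there are Sobolev solutions $u^j$, $j\in[0,1]$, with initial vorticity $\omega_0$, such that:
\begin{enumerate}
\item $u^j(t)\ne u^{j'}(t)$ whenever $j\neq j'$ and $0<t\le1$;
\item $\omega^j/r$ is supported in the unit ball and is transported by the regular Lagrangian flow of $u^j$, so it is equimeasurable with $\omega_0/r$ at all times;
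\item $\|\omega^j(t)\|_{L^\infty}\le Ct^{-K}$, where $C$ and $K$ depend only on $q$.
\end{enumerate}
\end{theorem}

\begin{corollary}[The threshold for uniqueness]\label{cor}
Let $1\le q\le\infty$. Sobolev solutions are unique for all $\omega_0\in L^1\cap L^\infty$ with $\omega_0/r\in L^{3,q}$ if and only if $q=1$.
\end{corollary}

\begin{remark}
By weak--strong uniqueness, the datum of Theorem~\ref{main} has no solution with bounded and integrable vorticity on any interval $(0,\delta)$. Thus the loss of boundedness found in \cite{BC26} also occurs here. The data of \cite{BC26} are smooth away from one point. Ours are built from smooth rings and vortex patches, and we do not claim that they are continuous.
\end{remark}

\subsection{Main Idea: Stretching Pulses and a Relay of Instabilities}
We place small \emph{cells} near the points $z=1/n$ of the axis. Cell $n$ is active around the time $1/n$, for a period of length about $n^{-2}$. During this period it amplifies the perturbation sent by cell $n+1$ and passes it to cell $n-1$. Three things are needed.

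\medskip\noindent\emph{A pulse.}
Since $\omega_0$ is small, a fast instability must first be created by stretching. A large number of weak nested rings, of total $L^{3,q}$ norm $O(n^{-2})$, stretch a very thin inner ring by a factor at least $cn^K$. Here $K$ can be chosen freely without increasing the number of rings. The same rings then compress the thin ring again. This switches the instability off before it saturates, so every cell can be controlled on the whole interval $[0,1]$.

\medskip\noindent\emph{An instability that survives the strain.}
The thin ring is deformed enormously during the pulse. We therefore give it a cross-section that is preserved by every linear flow: an elliptical patch containing a much smaller elliptical patch. The pair has a rotating state with exactly one unstable mode. It performs about $T=n^{K-3}$ turns during the pulse, which gives a gain $e^{cT}$. For large $K$ this beats all the losses caused by small length scales.

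\medskip\noindent\emph{A lower bound on transmission.}
The amplified perturbation has to leave the cell through the outer patch and all the rings. We avoid computing this directly. Conservation of the symplectic form reduces the emitted field to the response of the inner ellipse to an external strain, which is explicit. Where two consecutive pulses overlap, the coupling is then a nonzero Gaussian integral.

\subsection{Comparison with Earlier Constructions}
Vishik \cite{V18} derived non-uniqueness from instability for the forced planar Euler equations. Unforced planar non-uniqueness with vorticity in $L^p$ was proved recently by Choi \cite{Ch26}, Coiculescu \cite{Co26}, and Hou, Qin, Song and Zhang \cite{HQSZ26}. These are the closest earlier results. In particular, the idea of an instability that travels from small scales to large ones appears in \cite{Co26}. By Yudovich's theorem, the planar data must have unbounded vorticity. Here the initial vorticity is small in $L^\infty$, and the unbounded growth rates have to be produced by the flow.

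Nested rings driven by the strain of the outer ones were used in \cite{KJ22,CMZ25,BC26}; see also \cite{E21}. Prescribing the rings at a later time and solving backward follows \cite{CMZ25}. The fact that the ring profile can make the stretching exponent arbitrarily large is the key observation of \cite{BC26}. Ellipses in linear flows go back to Kida \cite{K81} and Neu \cite{N84}, and their stability theory to Love \cite{L93}; see also \cite{Dr90}. The symplectic form is that of \cite{MW83}.

\subsection{Notation Conventions}
Points and vectors of the meridional half-plane are written $x=z+ir$, and $\dd\m=r\dd r\dd z$. A \emph{field} is always axisymmetric, without swirl, and divergence-free. Its norms are those of its lift to $\R^3$. The field with stream function $\Psi$ is $\mathbf u[\Psi]=r^{-1}(\partial_r\Psi-i\partial_z\Psi)$. The velocity induced by $\xi$ has stream function $\int G(\cdot,x')\xi(x')\dd\m(x')$, where (see \cite{FS15})
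\begin{equation}\label{green}
G(x,x')=\frac{\sqrt{rr'}}{2\pi}\,\mathcal F\Big(\frac{|x-x'|^2}{rr'}\Big),\qquad
\mathcal F(s)=\int_0^\pi\frac{\cos\theta\dd\theta}{(2-2\cos\theta+s)^{1/2}} .
\end{equation}
At a point $z$ of the axis, $\nabla v=\mathsf S_z(v)\D$. Here $\mathsf S_z(v)=\partial_rv^r$ is the \emph{strain}, and $\D x=-2z+ir=-\frac12x-\frac32\bar x$. The velocity $u$ induced by $\xi$ satisfies
\begin{equation}\label{kernel}
\mathsf S_{z'}(u)=\int\mathsf k(x-z')\,\xi\dd\m,\qquad \mathsf k(x)=-\frac34\frac{r^2z}{|x|^5},\qquad\text{and}\quad
\mathsf S_z\big(\mathbf u[\mathsf k(\cdot-z')]\big)=-\frac{3}{|z-z'|^{5}} .
\end{equation}
To \emph{cut off a field in a ball} centered on the axis means to multiply its stream function by a smooth radial function that vanishes on the concentric half ball and equals $1$ outside the ball. We use without proof the classical local theory for smooth compactly supported vorticity: existence, differentiable dependence on parameters, and the logarithmic estimate for $\nabla u$; see \cite{EM70,MB02}.

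\subsection{Outline of the Paper}
Section~\ref{s:models} treats two ODE models. Section~\ref{s:cell} shows that a cell follows them, and Section~\ref{s:linear} computes its linear response. Section~\ref{s:relay} links the cells and proves the main results. Appendix~\ref{app} contains the contour dynamics.

\section{Two Reduced Models}\label{s:models}

\subsection{The Stretching Pulse}
For $\varphi\in C_c^\infty(\{z>0,\,r>0\})$ put
\[
F_\varphi(\lambda)=-\int\mathsf k(e^{\lambda\D}x)\,\varphi(x)\dd\m,\qquad
-\mathsf k(e^{\lambda\D}x)=\tfrac34\,r^2z\,(e^{2\lambda}r^2+e^{-4\lambda}z^2)^{-5/2}.
\]
Thus $-F_\varphi(\lambda)$ is the strain at the origin of a ring with profile $\varphi$ that has been stretched by the factor $e^\lambda$. The kernel and its first derivatives in $(\lambda,x)$ are $O(e^{-5|\lambda|})$, locally uniformly for $x$ in the open quadrant.

\begin{lemma}\label{l:dense}
Every $F\in C_c^\infty(\R)$ is a limit of functions $F_\varphi$ in the norm $\sup_\lambda e^{4|\lambda|}|F(\lambda)|$.
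\end{lemma}

\begin{proof}
Let $\Phi(\lambda)=e^{10\lambda}(1+e^{6\lambda})^{-5/2}$. Concentrating $\varphi$ at $e^{\lambda'\D}(1+i)$ shows that every translate $\Phi(\cdot+\lambda')$ lies in the closure of the linear space $\{F_\varphi\}$. The Fourier transform is a Beta integral,
\[
\widehat\Phi(s)=\frac{\Gamma(\frac{10-is}6)\,\Gamma(\frac{5+is}6)}{6\,\Gamma(5/2)} .
\]
Hence $1/\widehat\Phi$ is entire and grows at most exponentially in horizontal strips. For a Gaussian $g$ it follows that $F*g=\Phi*h$, where $\widehat h=\widehat F\widehat g/\widehat\Phi$ and $h$ decays faster than any exponential. So $F*g$ lies in the closure. Finally let $g$ tend to the Dirac mass.
\end{proof}

\begin{lemma}[Pulse profiles]\label{l:pulse}
For every $K\ge10$ there are profiles $\varphi_1,\varphi_2$, numbers $\mathsf a\in[0.9,1.1]$, $c_P\in\R$, $\tau_0>0$, and solutions of
\[
(\tau P')'=F_{\varphi_1}(P)\ \text{ on }\R,\quad P(0)=0,\qquad\qquad(\tau Q')'=F_{\varphi_2}(Q)\ \text{ on }(0,\infty),
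\]
with $\tau P'$ and $\tau Q'$ bounded, such that:
\begin{enumerate}
\item[(i)] $P=\mathsf a\log\tau+c_P+O(1/\tau)$ and $\tau P'\to\mathsf a$ as $\tau\to\infty$, and $P\le C-K\log(1+|\tau|)$ for $\tau\le1$;
\item[(ii)] $Q=\mathsf a\log\tau+O(\tau^4)$ and $\tau Q'=\mathsf a+O(\tau^4)$ as $\tau\to0$, and $Q\le C-K\log\tau$ for $\tau\ge1$;
\item[(iii)] $Q'>0$ on $(0,\tau_0)$ and $Q'<0$ on $(\tau_0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first allow right-hand sides in $C_c^\infty(\R)$. Take a smooth $P$ with $P'>0$ and $P(0)=0$, equal to $\log\tau$ for $\tau\ge2$ and to $-(K+1)\log|\tau|$ for $\tau\le-2$. It solves the first equation with $F_1=(\tau P')'\circ P^{-1}\in C_c^\infty$.

Next let $L=K+4$ and take $F_2\in C_c^\infty$ with $-1\le F_2\le0$ and $F_2=-1$ on $[-2L,2L]$. Let $Q$ be the solution equal to $\log\tau$ near $0$. Then $\tau Q'$ is nonincreasing, $1-\tau\le\tau Q'\le1$, and $\log\tau-\tau\le Q\le\log\tau$. Hence $(\tau Q')'=-1$ on $[1/2,L]$. So $\tau Q'$ has a single, simple zero, and $\tau Q'\le-K-2$ for $\tau\ge L$.

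Now use Lemma~\ref{l:dense} to replace $F_i$ by $F_{\varphi_i}$, with an error at most $\epsilon e^{-4|\lambda|}$. On bounded intervals the solutions change little; near $\tau=0$ use the integral equation for $P$. In the variable $y=\log|\tau|$ the equations read $P_{yy}=\tau F(P)$ and $Q_{yy}=\tau F(Q)$. Consider the ends $\tau\to\pm\infty$ for $P$ and $\tau\to0,\infty$ for $Q$. There the solution is outside the support of $F_i$. As long as its $y$-derivative has modulus at least $3/4$, the right-hand side is $O(\epsilon\min(\tau^4,\tau^{-2}))$. So this derivative changes by $O(\epsilon)$ and converges at the stated rates. Let $\mathsf a=1+O(\epsilon)$ be the limit of $\tau P'$, and let $Q$ be the solution asymptotic to $\mathsf a\log\tau$ at $0$. For small $\epsilon$ all the claims follow.
\end{proof}

We put $e^{Q}=0$ for $\tau\le0$. By (iii) there is a unique $\tau_*>1$ with $Q(\tau_*)=Q(\tau_*-1)$, and $\tau_*-1<\tau_0<\tau_*$. Fix $\delta_0\in(0,1/4)$ so small that for $|\tau-\tau_*|\le\delta_0$
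\begin{equation}\label{delta0}
\tau>1,\quad Q'(\tau)<0<Q'(\tau-1),\quad
\sup_{j\in\mathbb Z\setminus\{0,1\}}e^{Q(\tau-j)}<\min\big(e^{Q(\tau)},e^{Q(\tau-1)}\big).
\end{equation}

\subsection{Nested Ellipses}
Write a real-linear map of $\mathbb C$ with positive determinant as $Mw=M^+w+M^-\bar w$, and put
\[
\beta=M^-/\overline{M^+},\qquad\mu=M^-/M^+,\qquad U_\beta x=i(x-\beta\bar x).
\]
Inside the ellipse $M\{|w|\le1\}$, planar vorticity $2$ on that ellipse induces the velocity $U_\beta$. If $M$ is transported by the linear field $x\mapsto e_0x+e_1\bar x$, then
\begin{equation}\label{betamu}
\dot\beta=(e_0-\bar e_0)\beta+e_1-\bar e_1\beta^2,\qquad \dot\mu/\mu=e_1(1-|\beta|^2)/\beta .
\end{equation}
Take an ellipse of vorticity $2\Omega$, and add at its center an infinitesimal ellipse of vorticity $2\gamma\Omega$. In an external strain $S$ they obey
\begin{equation}\label{kida}
\dot M_1=(S\D+\Omega U_{\beta_1})M_1,\qquad \dot M_2=(S\D+\Omega U_{\beta_1}+\gamma\Omega U_{\beta_2})M_2 .
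\end{equation}
Put $\gamma_1=1$, $\gamma_2=\gamma$, $\beta_1=\varrho e^{i\phi}$ and $\beta_2=\zeta e^{i\phi}$. By \eqref{betamu},
\begin{equation}\label{ode}
\begin{aligned}
\dot\varrho&=-\tfrac32S(1-\varrho^2)\cos\phi,\qquad
\dot\phi=\Omega(1-\varrho^2)+\tfrac32S(\varrho^{-1}+\varrho)\sin\phi,\\
\dot\zeta&=i\Omega H(\zeta,\varrho)-\tfrac32S\big(e^{-i\phi}-\zeta^2e^{i\phi}+i\zeta(\varrho^{-1}+\varrho)\sin\phi\big),
\end{aligned}
\end{equation}
where $H=\gamma(1-|\zeta|^2)\zeta+(1+\varrho^2)\zeta-\varrho(1+\zeta^2)$.

\begin{lemma}\label{l:ellipse}
Let $\zeta_*=-1/3$, let $\varrho_*>0$ be small, and define $\gamma$ by $H(\zeta_*,\varrho_*)=0$. There are $\Lambda>0$, $g_\pm\in\mathbb C\setminus\{0\}$, and real linear forms $\pi_\pm$ in $(\delta\varrho,\delta\zeta)$ with the following properties.
\begin{enumerate}
\item[(i)] The forms $\delta\varrho,\pi_+,\pi_-$ are independent. For $S=0$, the linearization of \eqref{ode} at $(\varrho_*,\zeta_*)$ gives $\delta\dot\varrho=0$ and $\dot\pi_\pm=\pm\Lambda\Omega\pi_\pm$.
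\item[(ii)] At $(\varrho_*,\zeta_*)$, the value of $\pi_\pm$ on the coefficient of $S$ in \eqref{ode} is $\Re(g_\pm e^{i\phi})$.
\item[(iii)] At $(\varrho_*,\zeta_*)$ and for $S=0$ one has $\dot\mu_j/\mu_j=-2i\Omega\Theta_j$ with $\Theta_j$ real, and
\[
|\gamma_j|\,|\mu_j|^l\le\tfrac23|\gamma_j-l\Theta_j|\qquad(j=1,2,\ \ l\ge1,\ \ l\ne2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
As $\varrho_*\to0$ we have $\gamma\to-9/8$. With $\delta\zeta=X+iY$ one finds $\delta H=H_1X+iH_2Y+H_3\,\delta\varrho$, where all $H_i$ are real and
\[
H_2=\varrho_*(1-\zeta_*^2)/\zeta_*<0,\qquad H_1=H_2-2\gamma\zeta_*^2\to1/4 .
\]
Then (i) holds with $\Lambda=\sqrt{-H_1H_2}$ and $\pi_\pm=H_1X+H_3\,\delta\varrho\pm\Lambda Y$.

In the coefficient of $S$, the components $\varrho$ and $X$ are multiples of $\cos\phi$. The component $Y$ is $\frac32\big(1+\zeta_*^2-\zeta_*(\varrho_*^{-1}+\varrho_*)\big)\sin\phi$, and the factor is positive. This gives (ii).

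By \eqref{betamu}, $\Theta_1=\frac12(1-\varrho_*^2)$ and $\Theta_2=\frac12(1-\zeta_*^2)(\gamma+\varrho_*/\zeta_*)$. Thus $\Theta_1\to\frac12$ with $|\mu_1|\to0$, and $\Theta_2/\gamma\to\frac49$ with $|\mu_2|=\frac13$. Since $3^{-l}\le\frac35|1-\frac49l|$ for $l\neq2$, (iii) follows.
\end{proof}

We fix such a $\varrho_*<1/3$. Let $e_\pm$ be the variation of $\zeta$ alone on which $\pi_\pm=1$ and $\pi_\mp=0$. As complex numbers, $e_+$ and $e_-$ satisfy $\Im(\bar e_+e_-)\ne0$.

\section{A Single Cell}\label{s:cell}

\subsection{Parameters}\label{ss:par}
We may assume $q<\infty$. Fix an integer $K_0\ge40$ with $K_0(q-1)\ge6+2q$. Next we fix, in this order, a large $K$ and the profiles of Lemma~\ref{l:pulse}, a small $\epsilon_0>0$, a small $\nu>0$, and a large $n_0$. The cell of index $n\ge n_0$ has the parameters
\begin{gather*}
b=n^{-K_0},\qquad N'=n^{K_0+6},\qquad N=N'+n^{K_0+2},\qquad d=e^{-n},\\
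\Omega_*=n^{K-1},\qquad T=n^{K-3},\qquad \eta=T^{-3/4},\qquad \ell=e^{-\sqrt\nu\,T},\qquad R_k=\ell^{20}d^{\,k-1}.
\end{gather*}
We add the index $n$ when several cells are involved. Put $\bar t=1/n-t$ and $\tau=\tau_n(t)=n^2\bar t$. The \emph{core} of the pulse and its \emph{input window} are the time intervals
\[
\mathcal C_n=\{\nu\le\tau\le1/\nu\},\qquad J_n=[s_n^-,s_n^+]=\{|\tau-\tau_*|\le\delta_0\}.
\]
Let $t_n$ be the time at which $\tau=\tau_*-\frac12$. For bounded $\tau$ we have $\tau_{n\pm1}=\tau_n\mp1+o(1)$. Hence $J_n$, $t_n$ and $J_{n-1}$ lie in $\mathcal C_n$, in this order.

Constants $C,c>0$ do not depend on $\nu$ or $n$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ with $\nu$ fixed. A quantity is \emph{tame} if it is at most $e^{C\nu T}$, and
\[
X\lesssim Y\quad\text{means}\quad X\le e^{C\nu T}Y .
\]
For instance, $n^C$, $e^{Cn^6}$ and $d^{-N}$ are tame. Only finitely many tame factors occur, so for small $\nu$ each is at most $\ell^{-1/100}$.

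\subsection{The Rings}
An \emph{environment} is a field $E$ on $[0,1]\times\R^3$, continuous in time, with
\begin{equation}\label{env}
\|E(t)\|_{C^8}\le\epsilon_0,\qquad \|E(t)-E(t')\|_{C^2}\le|t-t'| .
\end{equation}
A cell contains $N$ smooth rings and markers $z_1,\dots,z_{N+1}$ on the axis. The marker $z_k$ moves with the sum of $E$ and the velocities of the rings $j<k$. Let $S_k$ be the strain of this sum at $z_k$, and put $S=S_{N+1}$.

\emph{Frame $k$} is the moving coordinate $(x-z_k(t))/R_k$. Passing to it changes neither time, vorticity, nor strain. In frame $k$, ring $k$ has relative vorticity $\xi_k$, vorticity $\omega_k$, and induced velocity $u_k$. The next marker is at $h_k=(z_{k+1}-z_k)/R_k$. The rings move with the sum of $E$, their own velocities, and a field $E'$ with
\begin{equation}\label{Eprime}
\|E'(t)\|_{C^8}\le\ell\quad\text{in frame }1 .
\end{equation}
Later $E'$ will be the velocity of the thin ring.

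Rings $k\le N'$ have the profile $\varphi_{(k)}=\varphi_1$, and we put $\sigma_k=kb$ and $\lambda_k^0=0$. The others have the profile $\varphi_{(k)}=\varphi_2$, and we put $\sigma_k=(k-N')b$. Let $\sigma_{N+1}=n^2$, and let $\lambda_k^0=\mathsf a\log(\sigma_k/n^6)-c_P$ for $N'<k\le N+1$. The logarithmic stretching of ring $k$ is
\[
\lambda_k(t)=\lambda_k^0+\int_{1/n}^tS_k .
\]
We call $e^{-\lambda_k\D}x$ the \emph{pulled-back coordinate} of frame $k$. In the \emph{reference configuration}, $\xi_k=b\varphi_{(k)}$ in this coordinate and $h_k=0$. We assume the following.
\begin{itemize}
\item[(A1)] At $t=1/n$ and in the pulled-back coordinate, $\xi_k$ is the image of $b\varphi_{(k)}$ under a measure-preserving map that moves points by at most $n^{-10}$, and $h_k$ is within $n^{-10}$ of $0$. Moreover $\|\nabla\xi_k\|_{L^\infty}\le\exp(n^7)$ at $t=0$ or at $t=1/n$.
\end{itemize}
Let $Q_0=Q-\mathsf a\log\tau$ for $\tau>0$ and $Q_0=0$ for $\tau\le0$. The model for $\lambda_k$ is
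\[
\bar\lambda_k=P(\sigma_k\bar t)\quad(k\le N'),\qquad
\bar\lambda_k=\lambda_k^0+P(n^6\bar t)+Q_0(\sigma_k\bar t)\quad(N'<k\le N+1).
\]
By Lemma~\ref{l:pulse}, for $k>N'$,
\begin{equation}\label{model2}
|\bar\lambda_k-Q(\sigma_k\bar t)|\le\frac{C}{n^6\bar t}\ \ \text{ if }\bar t\ge n^{-6},\qquad
e^{\bar\lambda_k}\le\frac{Cn^{-3}}{(1+n^6|\bar t|)^{K}}\ \ \text{ if }\bar t\le n^{-6}.
\end{equation}
For all $k$ and $t\in[0,1]$ we also have
\begin{equation}\label{model1}
|\bar\lambda_k|\le C\log n,\qquad e^{\bar\lambda_k}\le n^7,\qquad e^{-5|\bar\lambda_k|}\le C(1+\sigma_k|\bar t|)^{-2}.
\end{equation}

\begin{lemma}[Motion of the rings]\label{l:rings}
Assume \eqref{env}, \eqref{Eprime} and {\rm(A1)}. Then the motion of the rings exists on $[0,1]$ and has the following properties.
\begin{enumerate}
\item[(i)] $|\partial_t(\lambda_k-\bar\lambda_k)|\le\frac12$ and $|S_k|\le Cn^6$ for $k\le N+1$.
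\item[(ii)] In the pulled-back coordinate, $h_k$ and the particles of ring $k$ stay within $n^{-9}$ of their reference positions.
\item[(iii)] In frame $k\le N$, the velocity $B_k$ due to everything except ring $k$ is $S_k\D x+O(d^{1/2})$ in $C^7$ on $\{|x|\le d^{-1/10},\ |x-h_k|\ge d^{1/10}\}$. In frame $N+1$, the velocity $B$ due to $E$ and the rings is $S\D x+O(d^{1/2})$ in $C^7$ on $\{|x|\le d^{-1/10}\}$.
\item[(iv)] $\|\omega_k\|_{L^\infty}\le1/n$ and $\|\nabla u_k\|_{L^\infty}\le1$. Over $[0,1]$, $\|\nabla\xi_k\|_{L^\infty}$ changes by a factor at most $e^{Cn^6}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $F_{(k)}=F_{\varphi_{(k)}}$, and let a prime on $\lambda_k$ or $\bar\lambda_k$ denote $\partial_{\bar t}$.

\step{Step 1: consistency of the model.}
We claim that
\begin{equation}\label{consist}
\bar\lambda_k'=\sum_{j<k}bF_{(j)}(\bar\lambda_j)+O(n^{-2}).
\end{equation}
The profile equations give
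\[
\sigma P'(\sigma\bar t)=\int_0^\sigma F_{\varphi_1}(P(\sigma'\bar t))\dd\sigma',\qquad
\sigma Q_0'(\sigma\bar t)=\mathbf 1_{\bar t>0}\int_0^\sigma F_{\varphi_2}(Q(\sigma'\bar t))\dd\sigma' .
\]
The integrands have total variation at most $C$, so passing to Riemann sums costs $O(b)$. It remains to replace the integrand by $F_{\varphi_2}(\bar\lambda_j)$ for $j>N'$. If $\bar t\ge n^{-6}$, then $|F_{\varphi_2}'|\le C\sigma_j\bar t\le Cn^2\bar t$ between the two arguments, and \eqref{model2} gives an error $O(bn^{-4})$ per ring. If $\bar t\le n^{-6}$, both terms are $O(bn^{-4})$. There are $n^2/b$ such rings, and \eqref{consist} follows.

\step{Step 2: confinement.}
Assume (ii) and $|\lambda_k-\bar\lambda_k|\le1$ on an interval containing $1/n$. By \eqref{model1}, the distances from ring $k$ to $0$ and to $h_k$ lie between $n^{-C}$ and $n^C$. In frame $k$, an outer ring $j<k$ differs from its linear Taylor term by at most $n^Cd^{\,k-j}(1+|x|)^2$, and $E$ differs from its own by less. An inner ring $j>k$ contributes at most $n^Cd^{\,3(j-k)}|x-h_k|^{-2}$, and $E'$ contributes at most $\ell d^{-N}$. The derivatives obey the corresponding bounds. This proves (iii).

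Ring $k$ lies in the cylinder $r\le Ce^{\lambda_k}$, and $|\omega_k|\le Cbe^{\lambda_k}$. Integrating $|x-x'|^{-2}$ over the cylinder gives $|u_k|\le Cbe^{2\lambda_k}$. In the pulled-back coordinate, the particles and $h_k$ therefore have speed at most
\[
Cb\,(e^{\lambda_k}+e^{4\lambda_k})+n^Cd^{1/2}\le Cn^{28-K_0}.
\]
Since $K_0\ge40$, this improves (ii).

\step{Step 3: the stretching.}
By (ii) and \eqref{kernel}, ring $j$ contributes $-bF_{(j)}(\lambda_j)+O(bn^{-9})$ to $S_k$ for $k>j$. Since $Nb\le2n^6$, we get $|S_k|\le Cn^6$. Put $\Delta_k=\lambda_k-\bar\lambda_k$, which vanishes at $\bar t=0$. By \eqref{consist} and \eqref{model1},
\[
|\Delta_k'|\le2\epsilon_0+\sum_{j<k}b\,V(\sigma_j|\bar t|)\,|\Delta_j|,\qquad V(s)=C(1+s)^{-2}.
\]
Let $\mathcal V(s)=\exp\int_0^sV$. We claim that the right-hand side is at most $2\epsilon_0\mathcal V((k-1)b|\bar t|)$ for $k\le N'+1$. If this holds for $j<k$, then $|\Delta_j|\le2\epsilon_0|\bar t|\,\mathcal V((j-1)b|\bar t|)$. As $V$ decreases and $\mathcal V$ increases, the $j$-th term of the sum is at most $2\epsilon_0\int_{(j-1)b|\bar t|}^{jb|\bar t|}V\mathcal V$. The claim follows by induction.

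Repeat this for the second family, with $2\epsilon_0\mathcal V(\infty)$ in place of $2\epsilon_0$. We obtain $|\Delta_k'|\le2\epsilon_0\mathcal V(\infty)^2$ for all $k$. Choose $\epsilon_0\le1/10$ so that this is at most $\frac12$. This gives (i) and closes the bootstrap.

\step{Step 4: regularity.}
Let $G_k=\log(2+\|\nabla\xi_k\|_{L^\infty})$. The logarithmic estimate gives $\|\nabla u_k\|_{L^\infty}\le Cn^{7-K_0}(\log n+G_k)$, while $|\dot G_k|\le Cn^6+\|\nabla u_k\|_{L^\infty}$. By (A1), $G_k\le Cn^7$ throughout. This gives (iv) and the existence on $[0,1]$.
\end{proof}

\begin{remark}[The choice of $K$]\label{r:Pi}
Here and in Section~\ref{s:linear}, the factors $n^C$ in estimates for the rings are absolute powers of $N$, $\max_k|S_k|$ and $\max_ke^{|\lambda_k|}$. On the core these three quantities are at most $n^{2K_0}$, whatever $K$ is. So on the core all such factors are bounded by $\Pi=n^{K_1}$, where $K_1$ depends only on $K_0$. In particular, differentiating \eqref{kernel} along the particles and using \eqref{env} gives $|\dot S|\le\Pi$ on $\mathcal C_n$. We choose $K$ so large that
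\begin{equation}\label{K}
n^{200}\,\Pi^2\le T^{1/20}.
\end{equation}
\end{remark}

\subsection{The Patches}
In frame $N+1$ we place the relative vorticity $2\Omega_*(\mathbf 1_{D_1}+\gamma\mathbf 1_{D_2})$, where $D_2\subset D_1$. It moves with $B$ and its own velocity. With $w=e^{i\theta}$, write the Lagrangian parametrizations of the boundaries as
\begin{equation}\label{ansatz}
Z_j(\theta)=x_j+\ell^jM_j\big(w+W_j(\theta)\big),\qquad x_2=x_1+\ell M_1y,\qquad\text{and put}\quad\Omega=\Omega_*\Im x_1 .
\end{equation}
Here $W_j$ lies in the Wiener algebra $\mathbb A^2$, with norm $\|W\|=\sum_l(1+|l|)^2|\widehat W_l|$. Write $W=(W^\perp+iW^\parallel)w$ with real $W^\perp,W^\parallel$. We always require $\widehat{W}^\perp_{j,2}=0$, because the second normal mode is described by $M_j$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}[Contour equations]\label{l:contour}
Suppose that $|x_1|\le d^{-1/10}/2$, that $M_j^{\pm1}$ and $1/\Im x_1$ are tame, and that $\|W_j\|,|y|\le\ell^{1/2}$. The motion of the patches is then described by a system
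\begin{equation}\label{system}
\begin{aligned}
\dot x_1&=B(x_1),\qquad\quad \dot y=\cO(W_1)+\cO(\ell),\\
\dot W_j&=\gamma_j\Omega L_{M_j}W_j+\cO(W_j^2)+\cO(\ell),\\
\dot M_1&=(\nabla B(x_1)+\Omega U_{\beta_1})M_1+\cO(W_1^2)+\cO(\ell),\\
\dot M_2&=(\nabla B(x_1)+\Omega U_{\beta_1}+\gamma\Omega U_{\beta_2})M_2+\cO(W_1)+\cO(W_2^2)+\cO(\ell).
\end{aligned}
\end{equation}
Here $\cO(W_j^i)$ is an analytic function of the unknowns that vanishes to order $i$ at $W_j=0$ and has tame derivatives up to order three. The terms $\cO(\ell)$ and their first derivatives with respect to the unknowns and to $B\in C^6$ are $\lesssim\ell$. The operator $L_M$ and its derivative in $M$ are bounded on $\mathbb A^2$ by a power of $|M|+|M^{-1}|$. Moreover, $L_MW$ depends only on $W^\perp$, the function $(L_MW)^\perp$ has mean zero, and
\begin{equation}\label{love}
\widehat{(L_MW)}{}^\perp_l=i\Big(\widehat W^\perp_l+\bar\mu^{\,l}\,\overline{\widehat W^\perp_l}\Big)\qquad(l\ge1).
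\end{equation}
\end{lemma}

We impose three further conditions.
\begin{itemize}
\item[(A2)] $|x_1(t_n)-ie^{Q(\tau_*-1/2)}|\le1/n$.
\item[(A3)] At some time $s_n\in J_n$ one has $\|W_j\|,|y|\le\ell$ and $|\log\det M_j|\le1$.
\item[(A4)] $|\varrho-\varrho_*|+|\zeta-\zeta_*|\le\eta$ on $\mathcal C_n$.
\end{itemize}
By Lemma~\ref{l:rings} and (A2), $|x_1|\le n^C$ and $\log\Im x_1=\lambda_{N+1}+o(1)$ on $[0,1]$. Hence
\begin{equation}\label{Omega}
\begin{gathered}
\Omega\le C\Omega_*e^{\bar\lambda_{N+1}}\ \text{ on }[0,1],\qquad \Omega=\Omega_*\big(e^{Q(\tau)}+o(1)\big)\ \text{ for bounded }\tau,\\
\dot\Omega/\Omega=S+o(1)=-n^2\big(Q'(\tau)+o(1)\big)\ \text{ on }\mathcal C_n .
\end{gathered}
\end{equation}
In particular $S/\Omega=O(1/T)$ on the core. By \eqref{model2},
\begin{equation}\label{tails}
\int_0^1\Omega\le CT,\qquad\int_{[0,1]\setminus\mathcal C_n}\Omega\le C\nu T,\qquad \Omega(0)\le C/n .
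\end{equation}

\begin{lemma}[The patches remain elliptical]\label{l:patch}
Assume {\rm(A1)--(A3)}. Solve \eqref{system} from the time $s_n$, in both directions, for as long as the inequality in {\rm(A4)} holds at the times of the core. Then $M_j^{\pm1}$ are tame and $\|W_j\|+|y|\lesssim\ell$. The propagator of $\dot W=\gamma_j\Omega L_{M_j}W$ on $\{\widehat W^\perp_2=0\}$ is tame. On the core, \eqref{ode} holds with errors $O(d^{1/2})$. If {\rm(A4)} holds, the solution exists on $[0,1]$.
\end{lemma}

\begin{proof}
Assume for a bootstrap argument that $\|W_j\|,|y|\le\ell^{1/2}$ and $|M_j^{\pm1}|\le e^{C_1\nu T}$. The remainders in the equations for $M_j$ are then $\lesssim\ell^{1/2}$. On the core, $|\beta_j|\le\frac12$ and $\frac{\mathrm d}{\mathrm dt}\log\det M_j=-S+o(1)$, so $M_j^{\pm1}=O(1)$. Outside the core we use $|U_\beta|\le2$ and \eqref{tails}. This improves the bound on $M_j^{\pm1}$ if $C_1$ is large.

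Consider the linear equation. Outside the core, \eqref{love} shows that each $|\widehat W_l^\perp|$ changes at a rate at most $C\Omega$. On the core write $\widehat W_l^\perp=(\bar\mu_j/|\mu_j|)^{l/2}p_l$. By (A4) and \eqref{betamu},
\[
\dot p_l=i\Omega\big[\big(\gamma_j-l\Theta_j+O(l\eta)\big)p_l+\gamma_j|\mu_j|^l\bar p_l\big],
\]
where the term $O(l\eta)$ is real. Let $\mu_{j*}$ be the equilibrium value of $|\mu_j|$, and put
\begin{equation}\label{Ql}
\mathcal Q_l=|p_l|^2+\frac{\gamma_j\,\mu_{j*}^l}{\gamma_j-l\Theta_j}\,\Re p_l^2\quad(l\ge1,\ l\ne2),\qquad\mathcal Q_0=|\widehat W_0^\perp|^2 .
\end{equation}
By Lemma~\ref{l:ellipse}(iii), $\mathcal Q_l$ is comparable to $|p_l|^2$. It is conserved at the equilibrium. The errors enter $\dot{\mathcal Q}_l$ only with the factor $l\,2^{-l}$, so $\dot{\mathcal Q}_l=O(\eta\Omega)\mathcal Q_l$ uniformly in $l$. Thus $W^\perp$ has a tame propagator. The component $W^\parallel$ is the time integral of a tame operator applied to $W^\perp$.

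Duhamel's formula now gives $\|W_j\|\lesssim\ell$, and then $|y|\lesssim\ell$. This closes the bootstrap. The statement about \eqref{ode} follows from \eqref{system} and Lemma~\ref{l:rings}(iii).
\end{proof}

\begin{definition}
Let the rings and the patches move on $[0,1]$ with the sum of an environment $E$ and the velocity that they induce. Let $E'$ be the velocity of the patches, cut off in the ball $|x|\le d^{-1/2}$ of frame $N+1$. The cell is \emph{admissible} if \eqref{Eprime} and (A1)--(A4) hold.
\end{definition}

Let $\cB_n(t)$ be the ball of radius $n^{-3}$ about $z_1(t)$. The cell occupies a region of size $\lesssim\ell^{20}$ at its center, and the patches have area $\lesssim\ell^2$ in frame $N+1$. The Biot--Savart law gives
\begin{equation}\label{far}
\|E'\|_{C^9}+\|\partial_tE'\|_{C^9}\lesssim\ell^2\ \text{ in frame }1,\qquad
\|\tilde u\|_{C^9}+\|\partial_t\tilde u\|_{C^9}\lesssim\ell^{60},
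\end{equation}
where $\tilde u$ is the velocity of the cell in the original coordinates, cut off in $\cB_n(t)$.

\section{Linear Response of a Cell}\label{s:linear}

Fix an admissible cell and linearize its equations of motion. We group the variations as
\begin{gather*}
\Y=(\Y_0,\Y_1,\Y_2),\qquad\Y_0=(\delta z_1,\delta u_1,\delta h_1,\dots,\delta u_N,\delta h_N,\delta x_1),\\
\Y_1=(\delta W_1,\delta y,\delta M_1),\qquad\Y_2=(\delta W_2,\delta M_2).
\end{gather*}
The norm $\|\Y\|$ is the sum of the norms of the entries, with $\delta u_k$ measured in $L^2(\R^3)$.

A variation $v$ of the environment produces a source term $\mathsf I(t)v$ in the linearized equations. This term is also the variation obtained by displacing the whole cell along $v$. Let $\mathsf U(t,s)$ be the propagator for a fixed environment. Let $\mathcal G(t,s)v$ be the variation of the relative vorticity, in the original coordinates, that corresponds to $\mathsf U(t,s)\mathsf I(s)v$.

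For an input we write $\|v\|$ for the $C^8$ norm on $\frac12\cB_n$. For a variation $\delta\xi$ of the cell, $\|\delta\xi\|_{\rm out}$ is the $C^8$ norm outside $\cB_n$ of the velocity that it induces. Put
\[
A(t)=\Lambda\int_0^t\Omega,\qquad\kappa=\ell^{59},\qquad\langle\delta\xi,\Psi\rangle=\int\Psi\,\delta\xi\dd\m .
\]

\begin{proposition}[Linear response]\label{p:lin}
The following hold uniformly over admissible cells.
\begin{enumerate}
\item[(i)] For $0\le s\le t\le1$,
\[
\|\mathsf U(t,s)\mathsf I(s)v\|\lesssim e^{A(t)-A(s)}\|v\|,\qquad\|\mathcal G(t,s)v\|_{\rm out}\le\kappa\,e^{A(t)-A(s)}\|v\| .
\]
\item[(ii)] There are positive functions $\alpha,\alpha^*$ on $\mathcal C_n$, equal to $1$ at $t_n$, with
\[
\dot\alpha/\alpha=-\Lambda\Omega(1+O(\eta)),\qquad\dot\alpha^*/\alpha^*=\Lambda\Omega(1+O(\eta)),
\]
and there is $\Gamma=\ell^{108}e^{o(T)}$, such that for $s\in J_n$, $t\in J_{n-1}$ and $v^*=\mathbf u[\Psi^*]$,
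\begin{multline*}
\langle\mathcal G(t,s)v,\Psi^*\rangle=-\tfrac13\Gamma\,\alpha(s)\,\alpha^*(t)\Big[\mathsf S_{z_1(s)}(v)\,\mathsf S_{z_1(t)}(v^*)\,\Re(g_+e^{i\phi(s)})\,\Re(g_-e^{i\phi(t)})\\+O(T^{-2/3})\|v\|\|v^*\|\Big].
\end{multline*}
\end{enumerate}
\end{proposition}

The sign in (ii) is arranged by replacing $(\pi_-,g_-,e_-)$ by their negatives, once and for all, if necessary.

\begin{proof}
\textbf{Step 1: the rings.}
In frame $k$,
\[
\partial_t\delta\xi_k+(u_k+B_k)\cdot\nabla\delta\xi_k+(\delta u_k+\delta B_k)\cdot\nabla\xi_k=0 .
\]
By Lemma~\ref{l:rings}(iii) we may modify $B_k$ away from the ring so that $|\nabla B_k|\le Cn^6$ everywhere. Multiply by the stream function of $\delta u_k$ and integrate. The term with $\delta u_k\cdot\nabla\xi_k$ vanishes, and the transport term becomes $\int\delta u_k\otimes\delta u_k:\nabla(u_k+B_k)$ up to a constant factor. Hence
\[
\Big|\frac{\mathrm d}{\mathrm dt}\|\delta u_k\|_{L^2}\Big|\le Cn^6\|\delta u_k\|_{L^2}+n^C\|\delta B_k\|_{L^\infty(\operatorname{supp}\xi_k)} .
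\]
The field $\delta u_j$ is harmonic off ring $j$. At distance at least $n^{-C}$ from that ring,
\begin{equation}\label{harm}
|\nabla^i\delta u_j(x)|\le n^C(1+|x|)^{-2-i}\|\delta u_j\|_{L^2}\qquad(i\le9).
\end{equation}
An outer ring $j<k$ contributes $d^{\,j-k}\big[u_j(h+d^{\,k-j}x)-u_j(h)\big]$ to $B_k$, where $h=\sum_{j\le i<k}d^{\,i-j}h_i$. Its variation is at most $n^C(\|\delta u_j\|_{L^2}+\sum_{j\le i<k}|\delta h_i|)$. The contribution of $E$ is treated in the same way. An inner ring $j>k$ contributes at most $n^Cd^{\,3(j-k)}(\|\delta u_j\|_{L^2}+\sum_{k\le i<j}|\delta h_i|)$. The offset $h_k$ moves with $u_k$ and the outer part of $B_k$.

Number the entries $\delta z_1,\delta u_1,\delta h_1,\dots,\delta h_N$ by $i=0,\dots,2N$. Each entry acts on itself at a rate at most $Cn^6$ and on later entries with a coefficient at most $n^C$. It acts on an entry that is $i$ places earlier with a coefficient at most $n^Cd^{\,i}$. If the $i$-th entry is given the weight $d^{\,i/4}$, all the couplings become $o(1/N)$. So the ring block has a tame propagator. On the core we use no weights. By Remark~\ref{r:Pi}, $\|\Y_0\|$ changes there at a rate at most $\Pi$, apart from the influence of the patches, and $|\delta(\nabla B(x_1))|\le\Pi\|\Y_0\|$.

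\step{Step 2: proof of (i).}
Order the seven blocks as follows: the rings, $\delta x_1$, $\delta W_1$, $\delta W_2$, $\delta y$, $\delta M_1$, $\delta M_2$. Use \eqref{system}, the bound $\|W_j\|\lesssim\ell$, and the smallness of the patches. The action of a block on a later one is tame, and its action on an earlier one is $\lesssim\ell$.

The first five blocks have tame propagators, by Step 1 and Lemma~\ref{l:patch}. The map $M\mapsto U_{\beta(M)}M$ has a bounded derivative, so outside the core $\delta M_j$ acts on itself at a rate at most $C(\Omega+n^6)$. By \eqref{tails} this gives a tame factor. On the core, Lemma~\ref{l:ellipse}(i) and (A4) show that the block $\delta M_1$ is tame and that the block $\delta M_2$ grows by $\lesssim e^{|A(t)-A(s)|}$; the inequalities are written out in Step 3. Now weight the blocks by successive negative powers of a large tame number. Gronwall's lemma gives
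\[
\|\mathsf U(t,s)\|\lesssim e^{|A(t)-A(s)|}.
\]
The same argument shows that the subsystems for $\Y_0$ and for $(\Y_0,\Y_1)$ have tame propagators.

Clearly $\|\mathsf I(s)v\|\lesssim\|v\|$. By \eqref{harm} and scaling, $\|\delta\xi\|_{\rm out}\lesssim R_1^3\|\Y\|=\ell^{60}\|\Y\|$. This proves (i).

\step{Step 3: the dominant mode.}
On the core, use $\varrho$, $\phi$, $\zeta$, $\log\det M_j$ and $\arg M_j^+$ as coordinates for $(M_1,M_2)$. Let $\|W^\perp\|'=\sum_l(1+l)^2\mathcal Q_l^{1/2}$, with $\mathcal Q_l$ from \eqref{Ql}, and define
\begin{multline*}
\tn{\Y}=|\pi_+|+|\pi_-|+|\delta\varrho|+n^{-1}|\delta\phi|+\|\Y_0\|+|\delta y|\\
+\sum_j\Big(|\delta\log\det M_j|+\eta|\delta\arg M_j^+|+\ell^{-1/2}\big(\|\delta W_j^\perp\|'+\eta\|\delta W_j^\parallel\|\big)\Big).
\end{multline*}
We list the terms of the linearized equations in this norm.
\begin{itemize}
\item The terms $\pm\Lambda\Omega\pi_\pm$ come from Lemma~\ref{l:ellipse}(i). By (A4), their coefficients have errors $O(\eta\Omega)$.
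\item The variations $\delta\varrho$ and $\delta\Omega$ act on $\delta\phi$ with coefficients $O(\Omega/n)$.
\item All terms in the equations for $\delta\arg M_j^+$ and $\delta W_j^\parallel$ are $O(\eta\Omega)$, by the choice of weights. The norm $\|\delta W_j^\perp\|'$ changes under $\gamma_j\Omega L_{M_j}$ at the rate $O(\eta\Omega)$.
\item The terms containing $\nabla B$, its variation, or the ring block are $O(n\Pi)=O(\eta\Omega)$. So is the term $iH\,\delta\Omega$, because $H=O(\eta)$.
\item All remaining terms are $\lesssim\ell^{1/2}$.
\end{itemize}
Write $\Y=\pi_+e_++\Y^\flat$. Forward in time we obtain
\begin{equation}\label{cone}
\dot\pi_+=\Lambda\Omega\pi_++O(\eta\Omega)\tn{\Y},\qquad
\frac{\mathrm d}{\mathrm dt}\tn{\Y^\flat}\le\nu\Omega\tn{\Y^\flat}+O(\eta\Omega)|\pi_+| .
\end{equation}

Let $\Y^u$ be the solution equal to $e_+$ at the beginning of the core. By \eqref{cone} it stays in a cone $\tn{\Y^\flat}\le O(\eta)\pi_+$. Put $\alpha(s)=\pi_+(\Y^u(t_n))/\pi_+(\Y^u(s))$. Decompose any solution as $\Y=a(t)\Y^u+\mathbf Z$ with $\pi_+(\mathbf Z)=0$. Then
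\[
\dot a\,\pi_+(\Y^u)=O(\eta\Omega)\tn{\mathbf Z},\qquad \frac{\mathrm d}{\mathrm dt}\tn{\mathbf Z}\le2\nu\Omega\tn{\mathbf Z}.
\]
For $s\in J_n$ we have $\alpha(s)\ge e^{cT}\ge\ell^{-30}$. Since $4\nu<\Lambda$, integration gives
\[
\Y(t_n)=\alpha(s)\big(\pi_+(\Y(s))\,e_++O(\eta)\tn{\Y(s)}\big).
\]
Take $\Y(s)=\mathsf I(s)v$ with $\|v\|\le1$. Then $\tn{\Y(s)}\le\Pi$, and the gradient of $v$ at the patches is $\mathsf S_{z_1}(v)\D+O(\ell)$. By Lemma~\ref{l:ellipse}(ii),
\begin{equation}\label{forward}
\Y(t_n)=\alpha(s)\big(\mathsf S_{z_1(s)}(v)\Re(g_+e^{i\phi(s)})\,e_++O(\eta\Pi)\big)\quad\text{in the norm }\tn{\cdot}.
\end{equation}
The same argument backward in time defines $\alpha^*$. For $t\in J_{n-1}$ and $\|v^*\|\le1$, the solution with $\Y^*(t)=\mathsf I(t)v^*$ satisfies
\begin{equation}\label{backward}
\Y^*(t_n)=\alpha^*(t)\big(\mathsf S_{z_1(t)}(v^*)\Re(g_-e^{i\phi(t)})\,e_-+O(\eta\Pi)\big).
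\end{equation}

\step{Step 4: concentration on the inner patch.}
Our variations do not change $\m(D_j)$. Let $\mathcal K$ be the Biot--Savart kernel. Away from $D_j$, the velocity of patch $j$ is $2\gamma_j\Omega_*$ times
\[
\m(D_j)\,\mathcal K(x,x_j)+\int_{D_j}\big(\mathcal K(x,x')-\mathcal K(x,x_j)\big)\dd\m(x').
\]
The first term does not involve $(M_j,W_j)$. The derivative of the second in $(M_j,W_j)$ is $\lesssim\ell^{3j}|x-x_j|^{-2}$, with the corresponding bounds for its $x$-derivatives. In the equations for $\Y_1$, velocities are evaluated at $|x-x_2|\gtrsim\ell$ and divided by $\ell$. So $\Y_2$ forces $(\Y_0,\Y_1)$ by $\lesssim\ell^3\|\Y_2\|$. Likewise $(\Y_1,\Y_2)$ forces $\Y_0$ by $\lesssim\ell^3\|\Y_1\|+\ell^6\|\Y_2\|$. By Step 2, on $[s,t_n]$,
\begin{equation}\label{conc}
\|\Y_2\|\lesssim\alpha(s),\qquad\|\Y_1\|\lesssim\ell^3\alpha(s),\qquad\|\Y_0\|\lesssim\ell^6\alpha(s).
\end{equation}
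The marker $z_1$ moves with $E$ alone, so also $|\delta z_1|/R_{N+1}\lesssim\ell^{-20}\le\ell^6\alpha(s)$. The same bounds hold for $\Y^*$ on $[t_n,t]$, with $\alpha^*(t)$ in place of $\alpha(s)$.

\step{Step 5: reciprocity.}
Let $D_t$ be the material derivative of the full flow, and let $\delta\Psi$ be the stream function of the variation $\delta\xi$ given by $\Y$. The particles are displaced along $\mathbf u[\chi]$, where $D_t\chi=\delta\Psi$ and $\mathbf u[\chi(s)]=v$. Thus $\delta\xi=-\mathbf u[\chi]\cdot\nabla\xi$. Define $\chi^*$ from $\Y^*$ in the same way, with $\chi^*(t)=\Psi^*$. Put
\[
[\chi,\chi^*]=\langle\delta\xi,\chi^*\rangle=\int_{\rm rings}\xi\,\mathbf u[\chi]\cdot\nabla\chi^*\dd\m+\sum_j\xi^{(j)}\oint_{\partial D_j}\chi^*\dd\chi ,
\]
where $\xi^{(j)}$ is the jump of $\xi$ across $\partial D_j$. On that curve $\dd\chi=r\Im(\overline{\delta Z_j}\dd Z_j)$, where $\delta Z_j$ is the displacement in the fixed frame. This form is antisymmetric, and in Lagrangian labels it does not depend on time. By the symmetry of $G$,
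\[
\frac{\mathrm d}{\mathrm dt}[\chi,\chi^*]=[\delta\Psi,\chi^*]+[\chi,\delta\Psi^*]=-\langle\delta\xi^*,\delta\Psi\rangle+\langle\delta\xi,\delta\Psi^*\rangle=0 .
\]
Hence $\langle\mathcal G(t,s)v,\Psi^*\rangle=[\chi,\chi^*](t_n)$. We evaluate this with lengths measured in units of $R_{N+1}$, which produces a factor $R_{N+1}^5$.

On the rings, the displacement $\mathbf d=\mathbf u[\chi]$ satisfies $D_t\mathbf d=\mathbf d\cdot\nabla(u+E)+\delta u$. By \eqref{conc} its $L^2$ norm there is $\lesssim\ell^6\alpha$. So the rings contribute $\lesssim\ell^{12}\alpha\alpha^*$. On $\partial D_1$ we have $|\delta Z_1|\lesssim\ell^4\alpha$, and the contribution is $\lesssim\ell^{10}\alpha\alpha^*$.

On $\partial D_2$, \eqref{forward} and \eqref{conc} give $\delta Z_2=\ell^2\delta M_2w$ up to an error $\lesssim\ell^{5/2}\alpha$. A direct computation gives
\[
\Im\big(\overline{\delta M_2w}\;\partial_\theta(M_2w)\big)=\det M_2\Big(\tfrac12\delta\log\det M_2+\Re\Big(\frac{\overline{M_2^+}}{M_2^+}\,\frac{\delta\beta_2\,\bar w^2}{1-|\beta_2|^2}\Big)\Big),
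\]
and $\delta\beta_2=e^{i\phi}(\delta\zeta+i\zeta\delta\phi)$. By \eqref{forward}, both $\delta\log\det M_2$ and $\delta\phi$ are $O(n\eta\Pi)\alpha$. So the inner patch contributes a fixed nonzero multiple of
\[
\Omega_*\ell^8(\Im x_1\det M_2)^2\big(\Im(\overline{\delta\zeta}\,\delta\zeta^*)+O(n\eta\Pi)\alpha\alpha^*\big).
\]
Now insert \eqref{forward} and \eqref{backward}, and use $\Im(\bar e_+e_-)\neq0$, \eqref{K}, and $R_{N+1}^5=\ell^{100}e^{o(T)}$. This proves (ii).
\end{proof}

\section{Non-Uniqueness}\label{s:relay}

We now consider the cells $n_0\le n\le m$. All estimates are uniform in $m$. We first construct a solution in which every cell is admissible. We then perturb cell $m$ and follow the perturbation down to cell $n_0$. Finally we let $m\to\infty$.

\subsection{Overlap of the Pulses}
Let $|\tau_n(t)|\le C$. If $k-n$ is large, then $t-1/k\ge k^{-2}$, and \eqref{Omega} and \eqref{model2} give $\Omega_k\le1$. If $n-k$ is large, then $\tau_k\ge k(n-k)/(2n)$, so $\Omega_k\le C\Omega_{*,n}(n-k)^{1-K}$. For bounded $k-n$ we have $\Omega_k=\Omega_{*,n}(e^{Q(\tau_n-k+n)}+o(1))$. Together with Lemma~\ref{l:pulse}(iii) and \eqref{delta0}, this gives:
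\begin{itemize}
\item[(P1)] Between $J_n$ and $J_{n-1}$, the largest of the $\Omega_k$ is $\Omega_n$.
\item[(P2)] On $J_n$, $\ \Omega_k\le\min(\Omega_n,\Omega_{n+1})-c\,\Omega_{*,n}$ for $k\ne n,n+1$.
\item[(P3)] On $J_n$, $\ \frac{\mathrm d}{\mathrm dt}(\Omega_n-\Omega_{n+1})\ge cn^2\Omega_{*,n}$, and $\Omega_n-\Omega_{n+1}$ vanishes at a single time, at which $\tau_n=\tau_*+o(1)$.
\end{itemize}
At the two ends of the chain, $\Omega_m$ is the largest on $J_m$, and $\Omega_{n_0}$ is the largest on $J_{n_0-1}$.

Fix $\phi_*\in\R$ so that
\begin{equation}\label{phistar}
g_+\bar g_-\,e^{i\phi_*}\int_\R e^{-(\Lambda-i(1-\varrho_*^2))\upsilon^2/2}\dd\upsilon>0 .
\end{equation}

\subsection{The Reference Solution}
Write $z^{[n]}$ for the marker $z_1$ of cell $n$, and $\tilde u^{[n]}$ for the cut-off velocity of that cell, as in \eqref{far}.

\begin{proposition}\label{p:base}
There is a solution of the Euler equations on $[0,1]$ that consists of admissible cells $n_0,\dots,m$ in the environment $E=\sum_n\tilde u^{[n]}$, with $z^{[n]}(0)=1/n$. For $n<m$ it satisfies
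\begin{equation}\label{link}
\Omega_n(s_n)=\Omega_{n+1}(s_n),\qquad\phi_n(s_n)=\phi_{n+1}(s_n)+\phi_* .
\end{equation}
The rings are in the reference configuration at $t=1/n$, and $\|\nabla\xi_k(0)\|_{L^\infty}\le\exp(n^7)$. The quantities in {\rm(A2)} and {\rm(A3)} vanish, and {\rm(A4)} holds with $\eta/2$.
\end{proposition}

\begin{proof}
We use the Schauder--Tychonoff theorem. The unknowns are an environment $E$, fields $E_n'$ satisfying \eqref{Eprime}, and points $(p_n^+,p_n^-)\in[-1,1]^2$. The fields carry the topology of $C([0,1];C^8_{\rm loc})$. The unknowns form a closed convex set.

\step{Step 1: the rings.}
Let $z^{[n]}$ be the trajectory of $E$ that starts at $1/n$. By \eqref{env}, $|z^{[n]}-z^{[k]}|\ge\frac12|1/n-1/k|$, so the balls $\cB_n(t)$ are disjoint. Solve for the rings of cell $n$ by Lemma~\ref{l:rings}, starting from the reference configuration at $t=1/n$. Then solve $\dot x_1=B(x_1)$ with $x_1(t_n)=ie^{Q(\tau_*-1/2)}$. This determines $\Omega_n$. For $n<m$, let $s_n$ be the zero in (P3). Let $s_m$ be the midpoint of $J_m$.

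\step{Step 2: the patches.}
Treat $n=m,m-1,\dots,n_0$ in turn. Put $\eta_1=T^{-4/5}$, and let $\pi_\pm$ now denote the values of these forms on $(\varrho-\varrho_*,\zeta-\zeta_*)$. At the time $s_n$ prescribe
\[
W_j=0,\quad y=0,\quad\det M_j=1,\quad M_j^+>0,\quad\varrho=\varrho_*,\quad\pi_\pm=\eta_1p_n^\pm ,
\]
and prescribe $\phi_n$ by \eqref{link}, with $\phi_m(s_m)=0$. Solve \eqref{system} forward until $|\pi_+|=\eta_1$ or the core ends, and backward until $|\pi_-|=\eta_1$ or the core ends. Let $\eta_1\hat p_n^{\,+}$ and $\eta_1\hat p_n^{\,-}$ be the respective final values of $\pi_+$ and $\pi_-$. If cell $n+1$ was stopped before $s_n$, we use its final angle in \eqref{link}.

As long as $|\pi_\pm|\le\eta_1$ and $|\varrho-\varrho_*|\le\eta_1$, Lemma~\ref{l:patch} applies. By \eqref{ode} and $|\dot S|\le\Pi$,
\[
\frac{\mathrm d}{\mathrm dt}\Big(\varrho+\frac{3S\sin\phi}{2\Omega}\Big)=O\Big(\frac{\Pi}{\Omega_*}\Big),\qquad
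\dot\pi_\pm=\Omega\big(\pm\Lambda\pi_\pm+O(1/T)\big).
\]
The first relation gives $\varrho-\varrho_*=O(\Pi/T)=o(\eta_1)$. By the second, forward in time $\pi_-$ cannot leave $[-\eta_1,\eta_1]$, and $\pi_+$ can leave it only transversally. Backward in time the roles are exchanged. So the stopped solutions and the numbers $\hat p_n^{\,\pm}$ depend continuously on the unknowns. If $|\hat p_n^{\,\pm}|<1$, then (A4) holds with $\eta/2$, and Lemma~\ref{l:patch} extends the solution to $[0,1]$.

\step{Step 3: the fixed point.}
Multiply the velocity of the patches of cell $n$ by $1-\max_\pm|\hat p_n^{\,\pm}|$, with the product equal to zero when this factor vanishes. With this modified velocity, form the cut-off fields $E_n'$ and $\tilde u^{[n]}$ of \eqref{far}. The new unknowns are $\sum_n\tilde u^{[n]}$, these fields $E_n'$, and the projections of $p_n^\pm-\hat p_n^{\,\pm}$ onto $[-1,1]$. This map is continuous. By \eqref{far}, it maps our convex set into a compact subset of itself. So it has a fixed point.

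If $|p_n^\pm|=1$, then $\hat p_n^{\,\pm}=p_n^\pm$ and the new value is $0$. At a fixed point we therefore have $|p_n^\pm|<1$ and $\hat p_n^{\,\pm}=0$. Thus no modification takes place. On $\frac12\cB_n$ the field $E$ is the velocity of the other cells, and on the rings $E_n'$ is the velocity of the patches. Every particle thus moves with the full Biot--Savart velocity. The bound on $\nabla\xi_k(0)$ follows from Lemma~\ref{l:rings}(iv).
\end{proof}

\subsection{The Relay}
Let $f_0$ be a smooth compactly supported field equal to $\D x$ on the unit ball. Choose an interval of length $c/\Omega_{*,m}$ in $J_m$ on which the reference solution has $\Re(g_+e^{i\phi_m})\ge|g_+|/2$. Let $0\le\psi\le1$ be a standard bump function on this interval, and put $f=\psi(t)f_0(x)$.

For $\vartheta\ge0$, start from the reference solution at $t=0$ and add $\vartheta f$ to the environment of cell $m$ only. In Lagrangian variables this is an ODE in a Banach space, by the classical theory for the rings and by Lemma~\ref{l:contour} for the patches. Its solution $u^\vartheta$ is $C^1$ in $\vartheta$.

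Call $\vartheta$ \emph{good} if the solution exists on $[0,1]$, the balls $\cB_n$ are disjoint, all cells are admissible, and on each core $\Omega_n$ and $\phi_n$ are within $1/n$ of their reference values. The times $s_n$ remain those of Proposition~\ref{p:base}.

Fix a good $\vartheta$. Let $\delta\xi_n$ be the $\vartheta$-derivative of the relative vorticity of cell $n$. Let $f_n$ be the velocity induced by $\sum_{k\ne n}\delta\xi_k$, and let $\cW_n=\sum_{k\ne n}\|\delta\xi_k\|_{\rm out}$. For $n=m$, add $f$ to $f_n$ and $\|f\|$ to $\cW_n$. Then $\|f_n\|\le\cW_n$ and
\[
\delta\xi_n(t)=\int_0^t\mathcal G_n(t,s)f_n(s)\dd s .
\]
Define the \emph{received amplitude} and a majorant by
\[
a_n=\int_{J_n}\alpha_n\,\Re(g_+e^{i\phi_n})\,\mathsf S_{z^{[n]}}(f_n)\dd s,\qquad
I_n(t)=\int_0^te^{A_n(t)-A_n(s)}\cW_n(s)\dd s .
\]
Choose $t_*\in J_{n_0-1}$ at which the reference solution has $\Re(g_-e^{i\phi_{n_0}})=|g_-|$. Our observable is the strain at the point $z=1$ of the axis,
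\[
\mathcal J(\vartheta)=\mathsf S_1\big(u^\vartheta(t_*)\big).
\]

\begin{proposition}[Amplification along the chain]\label{p:relay}
For good $\vartheta$ one has $a_m\ge1$ and
\[
a_{n-1}\ge e^{cT_n}a_n\ \ (n_0<n\le m),\qquad I_n(1/n)\le e^{CT_n}a_n\ \ (n_0\le n\le m),\qquad\mathcal J'(\vartheta)\ge c_0\,a_{n_0},
\]
where $c_0>0$ does not depend on $m$ or $\vartheta$.
\end{proposition}

\begin{proof}
At stage $n$, write $X\preceq Y$ for $X\le e^{o(T)}Y$, where $T=T_n$. Note that $\kappa_{n-1}\preceq\kappa_n=\kappa$. Up to such factors, $\alpha_n(s)$ equals $e^{A_n(t_n)-A_n(s)}$ and $\alpha^*_n(t)$ equals $e^{A_n(t)-A_n(t_n)}$.

For a set $\cN$ of indices let $I^\cN=\max_{k\notin\cN}I_k$. By Proposition~\ref{p:lin}(i), $\|\delta\xi_k\|_{\rm out}\le\kappa_kI_k$, and $\sum_k\kappa_k\le1$. So at times when $f=0$,
\begin{equation}\label{star}
\frac{\mathrm d}{\mathrm dt}I^\cN\le\Big(1+\Lambda\max_{k\notin\cN}\Omega_k\Big)I^\cN+\sum_{k\in\cN}\|\delta\xi_k\|_{\rm out}.
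\end{equation}
We prove by descending induction that $a_n>0$ and
\begin{equation}\label{Hn}
\int_{J_n}\alpha_n\cW_n\le n^{70}a_n,\qquad(\alpha_nI_n)(s_n^-)\le\kappa_na_n,\qquad(\alpha_nI^{\{n\}})(s_n^+)\le\kappa_n^{0.9}a_n .
\end{equation}

\step{Step 1: the case $n=m$.}
All $I_k$ vanish before the support of $\psi$. Put $a=\int\alpha_m\psi$, so that $a\ge e^{cT}$. Apply \eqref{star} on $J_m$, first with $\cN=\emptyset$ and the additional source $\|f\|$, then with $\cN=\{m\}$. We get $\alpha_mI_m\preceq a$ and $\alpha_mI^{\{m\}}\preceq\kappa a$. Since $\|f_m-f\|\le I^{\{m\}}$, the amplitude $a_m$ is comparable to $a$. So $a_m\ge1$ and \eqref{Hn} holds.

\step{Step 2: the output of cell $n$.}
Assume \eqref{Hn}, and put
\[
\cE(t)=a_n\exp\Big(\Lambda\int_{t_n}^t\max_k\Omega_k\Big).
\]
By \eqref{Hn} and (P1), $I^\emptyset(s_n^+)\preceq\cE(s_n^+)$. Applying \eqref{star} with $\cN=\emptyset$ and then with $\cN=\{n\}$ gives
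\begin{equation}\label{envelope}
I^\emptyset\preceq\cE,\qquad\cW_n\le I^{\{n\}}\preceq\kappa^{0.9}\cE\qquad\text{on }[s_n^+,1].
\end{equation}
In particular $I_n(1/n)\le e^{CT}a_n$. For $t\in J_{n-1}$ put $\Xi(t)=\int_{J_n}\mathcal G_n(t,s)f_n(s)\dd s$. The inputs before $J_n$ are controlled by \eqref{Hn}, and those after $J_n$ by \eqref{envelope}. Thus
\begin{equation}\label{rest}
\|\delta\xi_n-\Xi\|_{\rm out}\preceq\kappa^{1.9}\cE\preceq\ell^4\,\Gamma_n\cE\qquad\text{on }J_{n-1}.
\end{equation}

A derivative of order at most $8$ of the induced velocity, at a point outside $\cB_n$, has the form $\langle\,\cdot\,,\Psi^*\rangle$ with $\|\mathbf u[\Psi^*]\|\le Cn^{57}$. Integrate Proposition~\ref{p:lin}(ii) over $s\in J_n$, and use \eqref{Hn}, \eqref{K} and \eqref{kernel}. For $t\in J_{n-1}$ and axis points $z'\notin\cB_n$, the velocity $v_\Xi$ induced by $\Xi$ satisfies
\begin{equation}\label{output}
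\begin{gathered}
\|\Xi\|_{\rm out}\le n^{60}\,\Gamma_na_n\alpha_n^*,\\
\mathsf S_{z'}(v_\Xi)=\Gamma_na_n\alpha^*_n\Big(|z'-z^{[n]}|^{-5}\Re(g_-e^{i\phi_n})+O(T^{-1/2})\Big).
\end{gathered}
\end{equation}

\step{Step 3: the other cells are negligible.}
Let $n>n_0$ and write $J=J_{n-1}=[s^-,s^+]$. Put
\[
\bar a=\Gamma_na_n\int_J\alpha_{n-1}\alpha_n^*\dd t,\qquad\cE_*=\cE(t_{n-1}).
\]
By (P1)--(P3), $\bar a\preceq\Gamma_n\cE_*\preceq\bar a$ and $\alpha_{n-1}\cE\preceq\cE_*$ on $J$. Moreover $(\alpha_{n-1}\cE)(s^-)\le e^{-cT}\cE_*$, where $c$ does not depend on $\nu$. For small $\nu$, \eqref{envelope} therefore gives
\begin{equation}\label{start}
(\alpha_{n-1}I^\emptyset)(s^-)\le\kappa^2\bar a .
\end{equation}
By \eqref{rest} and \eqref{output}, $\alpha_{n-1}\|\delta\xi_n\|_{\rm out}\preceq\bar a$ on $J$, and its integral over $J$ is at most $2n^{60}\bar a$.

We now use \eqref{star} three times. For $\cN=\{n\}$, the largest rate on $J$ is $\Lambda\Omega_{n-1}$. Hence $\alpha_{n-1}I^{\{n\}}\preceq\bar a$, and so $\alpha_{n-1}\|\delta\xi_{n-1}\|_{\rm out}\preceq\kappa\bar a$ on $J$. For $\cN=\{n,n-1\}$, (P2) gives
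\[
\frac{\mathrm d}{\mathrm dt}(\alpha_{n-1}I^\cN)\le-c\,\Omega_*\,\alpha_{n-1}I^\cN+\alpha_{n-1}\big(\|\delta\xi_n\|_{\rm out}+\|\delta\xi_{n-1}\|_{\rm out}\big).
\]
Therefore $\int_J\alpha_{n-1}I^\cN\le Cn^{60}\bar a/\Omega_*$. With \eqref{rest} this yields
\begin{equation}\label{input}
\int_J\alpha_{n-1}\|f_{n-1}-v_\Xi\|=o(\bar a),\qquad\int_J\alpha_{n-1}\cW_{n-1}\le3n^{60}\bar a .
\end{equation}
For $\cN=\{n-1\}$, the largest rate is $\Lambda\Omega_n$. Integrate over $[s_{n-1},s^+]$, starting from \eqref{envelope}, and use (P3):
\begin{equation}\label{end}
(\alpha_{n-1}I^{\{n-1\}})(s^+)\preceq e^{-cT}\cE_*+\kappa\bar a\preceq\kappa\bar a .
\end{equation}

\step{Step 4: the coupling.}
By \eqref{output} and \eqref{input},
\[
a_{n-1}=\Gamma_na_n\int_J\frac{\alpha_{n-1}\alpha_n^*}{|z^{[n-1]}-z^{[n]}|^5}\,\Re(g_+e^{i\phi_{n-1}})\,\Re(g_-e^{i\phi_n})\dd t+o(\bar a).
\]
The distance is at most $1$, and by \eqref{env} it is constant on $J$ up to a factor $1+o(1)$. Put
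\[
\upsilon=(c_1n^2\Omega_*)^{1/2}(t-s_{n-1}),\qquad c_1=e^{Q(\tau_*)}\big(Q'(\tau_*-1)-Q'(\tau_*)\big)>0 .
\]
By \eqref{Omega} and \eqref{link}, $\int_{s_{n-1}}^t(\Omega_{n-1}-\Omega_n)\to\upsilon^2/2$ locally uniformly. The relative errors $O(\eta)$ in the rates of $\alpha_{n-1}$, $\alpha_n^*$ and of the angles contribute only $O(T^{-1/4}|\upsilon|)$. Hence
\[
\frac{(\alpha_{n-1}\alpha_n^*)(t)}{(\alpha_{n-1}\alpha_n^*)(s_{n-1})}\to e^{-\Lambda\upsilon^2/2},\qquad
\phi_{n-1}-\phi_n\to\phi_*+\tfrac12(1-\varrho_*^2)\upsilon^2 .
\]
By (P3), the quotient is bounded on $J$ by $Ce^{-c\upsilon^2}$. The product of the two real parts equals
\[
\tfrac12\Re\big(g_+\bar g_-e^{i(\phi_{n-1}-\phi_n)}\big)+\tfrac12\Re\big(g_+g_-e^{i(\phi_{n-1}+\phi_n)}\big).
\]
The second phase has $\upsilon$-derivative $T^{1/2}(c+o(1))$ on compact sets. Taking this phase as the variable of integration, the Riemann--Lebesgue lemma shows that its contribution tends to zero. The first term has a positive limit, by \eqref{phistar}. We conclude that $a_{n-1}\ge c\bar a$.

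Now \eqref{input}, \eqref{start} and \eqref{end} give \eqref{Hn} for $n-1$. Moreover $\cE_*\ge e^{c'T}a_n$ with $c'>0$ independent of $\nu$, while $\Gamma_n=e^{-108\sqrt\nu\,T+o(T)}$. So $a_{n-1}\ge e^{cT}a_n$ for small $\nu$.

\step{Step 5: the observable.}
Let $n=n_0$. On $J_{n-1}$ we now have $\cE\preceq a_n\alpha_n^*$. By \eqref{envelope}, the cells $k>n$ contribute at most $(\sum_{k>n}\kappa_k)I^{\{n\}}\preceq\kappa^{1.9}\cE$ to $\mathcal J'$. Thus \eqref{rest} and \eqref{output} give $\mathcal J'(\vartheta)\ge c\,\Gamma_na_n\alpha_n^*(t_*)\ge c_0a_n$.
\end{proof}

\subsection{Bootstrap Improvement}

\begin{proposition}\label{p:range}
There is $j_0>0$, independent of $m$, with the following property. For every $j\in[0,1]$ there is a good $\vartheta\le e^{-T_m}$ with $\mathcal J(\vartheta)=\mathcal J(0)+jj_0$.
\end{proposition}

\begin{proof}
Suppose that all parameters in $[0,\vartheta]$ are good and that $\mathcal J(\vartheta)-\mathcal J(0)\le j_0$. By Proposition~\ref{p:relay},
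\[
\int_0^\vartheta a_n\dd\vartheta'\le\frac{j_0}{c_0}\exp\Big(-c\sum_{n_0<k\le n}T_k\Big).
\]
Since $T_n=n^{K-3}$, we have $T_n=o(\sum_{n_0<k\le n}T_k)$. Given $C_2$, we can therefore choose $j_0$, independent of $m$, so that the right-hand side is at most $e^{-C_2T_n}$ for every $n$. As $a_m\ge1$, this gives $\vartheta\le e^{-T_m}$.

For $t\le1/n$, Propositions~\ref{p:lin}(i) and \ref{p:relay} bound the variation $\Y$ of cell $n$ by $e^{CT_n}a_n$. The same bound holds for $\int_0^{1/n}\cW_n$. Take $C_2$ large and integrate in $\vartheta'$. On $[0,1/n]$, which contains $\mathcal C_n$, all the variables of cell $n$ are then within $e^{-T_n}$ of their reference values.

This strictly improves (A2)--(A4) and the conditions on $\Omega_n$ and $\phi_n$. The fields $u_k$ are Lipschitz, so they are within $Ce^{-2T_n/5}$ of their reference values in $L^\infty$. By Gronwall's lemma, the particles of the rings are within $e^{-T_n/3}$ of their reference trajectories up to the time $1/n$. This improves (A1). The bounds \eqref{env} and \eqref{Eprime} and the separation of the balls are improved by \eqref{far} and $\vartheta\le e^{-T_m}$.

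Hence slightly larger parameters are good. The bounds of Section~\ref{s:cell} also show that a limit of good parameters is good. So the increasing function $\mathcal J$ reaches $\mathcal J(0)+j_0$ within the good range, and it takes all the intermediate values.
\end{proof}

\subsection{Proofs of Theorem~\ref{main} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\xi^{m,j}$ be the relative vorticity given by Proposition~\ref{p:range}. Its initial value $\xi_0^m$ does not depend on $j$, and its support stays in $\{|x|\le1/2\}$.

\step{Step 1: uniform bounds.}
In the original coordinates, ring $k$ of cell $n$ has $|\xi|\le Cb/R_k$ and volume at most $CR_k^3$. The $R_k$ decrease geometrically. So each range of levels between $Cb/R_{k-1}$ and $Cb/R_k$ contributes at most $Cb^q$ to the $q$-th power of the Lorentz norm. The rings of cell $n$ thus have norm at most $CbN^{1/q}\le Cn^{-2}$, by the choice of $K_0$. The patches have norm $O(\Omega_*\ell^{2/3})$. Together with Lemma~\ref{l:rings}(iv) and \eqref{tails}, this gives
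\[
\|\xi^{m,j}(t)\|_{L^{3,q}}\le C/n_0,\qquad\|r\xi_0^m\|_{L^\infty}\le C/n_0 .
\]
For large $n_0$ we obtain the required smallness.

Cell $n$ has volume at most $\ell_n$ and vorticity at most $Cn^K$. Therefore
\[
\|\omega^{m,j}(t)\|_{L^p}\le C\sum_nn^K\ell_n^{1/p}<\infty\qquad(1\le p<\infty).
\]
By \eqref{Omega} and \eqref{model2}, $\Omega_n(t)\le1$ if $n>2/t$. Hence $\|\omega^{m,j}(t)\|_{L^\infty}\le Ct^{-K}$.

\step{Step 2: the limit.}
Pass to a subsequence in $m$, independent of $j$, along which $\xi_0^m\rightharpoonup\xi_0$ in $L^2$, the times $t_*$ converge to some $t_\infty>0$, and the values $\mathcal J(0)$ converge to some $\mathcal J_\infty$. Put $\omega_0=r\xi_0$.

Fix $j$. The functions $\xi^{m,j}$ are bounded in $L^\infty L^2$, and their velocities are bounded. They solve \eqref{transport} up to a term of size $O(e^{-T_m})$ in $L^\infty H^{-1}$. So a further subsequence converges in $C([0,1];L^2_{\rm weak})$ to some $\xi^j$, and the vorticities converge in $C([0,1];L^4_{\rm weak})$. The Biot--Savart operator is compact from $L^4$ of the unit ball to $L^2\cap L^\infty(\R^3)$. Hence the velocities converge in $C([0,1];L^2\cap L^\infty)$ to the velocity $u^j$ induced by $\xi^j$.

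Thus $\xi^j$ solves \eqref{transport} with datum $\xi_0$ and inherits the bounds of Step 1. Multiplying \eqref{transport} by the smooth vector field $re_\theta$ gives the vorticity equation, so $u^j$ is a Sobolev solution. By the theory of DiPerna and Lions \cite{DL89}, a solution in $L^\infty L^2$ of the transport equation with a bounded divergence-free velocity in $L^\infty H^1$ is transported by the regular Lagrangian flow. This proves (2) and (3).

\step{Step 3: the solutions are different.}
By \eqref{kernel}, $\mathsf S_1(u^j(t_\infty))=\mathcal J_\infty+jj_0$. So the solutions are pairwise different at $t_\infty$. By (3), they have bounded vorticity on every interval $[\delta,1]$. There Yudovich's argument, recalled below, gives uniqueness forward and backward in time. This proves (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For $q>1$, use Theorem~\ref{main}. For $q=1$, let $u$ be Danchin's solution and let $u'$ be a Sobolev solution with the same datum. Since $u^r/r$ is bounded, the vorticity of $u$ is bounded in $L^1\cap L^\infty$. So $\|\nabla u\|_{L^p}\le Cp$ for $p\ge2$. Both velocities lie in $L^\infty(H^1\cap L^\infty)$, so $e(t)=\|u-u'\|_{L^2}^2$ satisfies
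\[
|\dot e|\le2\int|\nabla u|\,|u-u'|^2\le Cp\,e^{1-1/p}.
\]
Thus $e(t)\le(Ct)^p$. Let $p\to\infty$ and iterate in time to get $u=u'$.
\end{proof}

\appendix
\section{Contour Dynamics of Thin Rings}\label{app}

\begin{proof}[Proof of Lemma~\ref{l:contour}]
\textbf{Step 1: a boundary integral.}
Formulas of this type are classical \cite{P86}. The expansion of the complete elliptic integrals gives $\mathcal F(s)=\mathcal F_1(s)\log s+\mathcal F_2(s)$, where $\mathcal F_1,\mathcal F_2$ are analytic near $0$ and $\mathcal F_1(0)=-\frac12$. Call a kernel \emph{logarithmic} if it has the form $\mathsf A(x,x')\log|x-x'|+\mathsf B(x,x')$, with coefficients analytic for $|x-x'|\le cr$.

By \eqref{green}, $r'G$ is logarithmic, and so is $(\nabla_x+\nabla_{x'})(r'G)$. Any logarithmic kernel $g$ is the $x'$-divergence of $(x'-x)\int_0^1s\,g(x,x+s(x'-x))\dd s$, which is again logarithmic. By the divergence theorem, near a small patch $D$ the velocity induced by $\xi=\mathbf 1_D$ is
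\begin{equation}\label{bi}
\oint_{\partial D}\big(\mathsf A(x,x')\log|x-x'|+\mathsf B(x,x')\big)\dd x',\qquad\mathsf A(x,x)=-\frac r{2\pi}\,\mathrm{Id},
\end{equation}
where $\mathsf A,\mathsf B$ are analytic matrix-valued functions.

\step{Step 2: analyticity.}
Let $X=M(w+W)$, and let $\mathsf A$ be analytic on a polydisc much larger than $\|X\|$. We claim that
\[
X\mapsto\int g(\theta,\theta')\log|X(\theta)-X(\theta')|\dd\theta',\qquad g=\mathsf A(X(\theta),X(\theta'))\,\partial_{\theta'}X(\theta'),
\]
is analytic on $\mathbb A^2$ near $Mw$. Its bounds and the inverse of its radius of convergence are at most powers of $|M|+|M^{-1}|$.

Let $\mathbb A^1(\mathbb T^2)$ be the Wiener algebra with weight $1+|l|+|l'|$. Both $g$ and $\partial_\theta g$ belong to it. The divided difference $\Delta X=(X(\theta)-X(\theta'))/(w-w')$ satisfies $\|\Delta X\|_{\mathbb A^1}\le C\|X\|$. Moreover, $\Delta(Mw)=M^+(1-\mu\bar w\bar w')$ is invertible in this algebra, with polynomial bounds. So $1/\Delta X$ and $\log|\Delta X|$ are given by convergent power series in $W$ and $\overline W$. Split
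\[
\log|X(\theta)-X(\theta')|=\log|w-w'|+\log|\Delta X| .
\]
Differentiate the integral once in $\theta$; we must bound the result in $\mathbb A^1(\mathbb T)$. The terms with $\partial_\theta g$ are harmless. The derivative of $\log|w-w'|$ gives a Hilbert transform. The remaining terms have the form $\int\tilde g\,\partial_\theta\Delta X\dd\theta'$ with $\tilde g\in\mathbb A^1(\mathbb T^2)$, or its conjugate. Now $\partial_\theta\Delta(w^l)$ is a sum of exponentials with distinct $\theta'$-frequencies, whose coefficients and frequencies are at most $|l|$. Each Fourier mode of $\tilde g$ selects at most one of them. So these terms are bounded by $C\|\tilde g\|_{\mathbb A^1}\|X\|$, which proves the claim. At points away from the curve the kernel is analytic, and the corresponding bounds are immediate.

\step{Step 3: linearization at an ellipse.}
The planar velocity of a patch of vorticity $2$ with boundary $X$ is
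\[
\mathsf V[X](x)=-\frac1\pi\oint\log|x-X|\dd X .
\]
For $X=Mw$ it equals $U_\beta x$ on the closed ellipse. By Step 2,
\[
M^{-1}\big(\mathsf V[X](X)-U_\beta X\big)=L_MW+\cO(W^2)\qquad\text{for }X=M(w+W),
\]
which defines $L_M$. The left side vanishes for every reparametrization of the ellipse, so $L_MW$ depends only on $W^\perp$. The normal flux of a velocity is minus the tangential derivative of its planar stream function. Hence
\[
(L_MW)^\perp=-\partial_\theta\,\frac1\pi\int\big(\log|w-w'|+\log|1-\mu\bar w\bar w'|\big)W^\perp(\theta')\dd\theta' .
\]
Expanding the two logarithms in Fourier series gives \eqref{love}.

\step{Step 4: the system.}
Let $X_j=M_j(w+W_j)$, and let $\mathsf u^j$ be the velocity of patch $j$. Rescale \eqref{bi} and use $\oint\dd X_j=0$. On and inside the curve,
\[
\ell^{-j}\,\mathsf u^j(x_j+\ell^jx)=\gamma_j\Omega\,\mathsf V[X_j](x)+\cO(\ell),
\]
because $\log(1/\ell)$ is tame. On $\partial D_1$ we have $\ell^{-1}\mathsf u^2=\cO(\ell)$.

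Let $x_1$ move with $B$, and let $x_2$ move with $B+\mathsf u^1$. Then
\[
\ell^{-1}\mathsf u^1(x_2)=\Omega U_{\beta_1}M_1y+\cO(W_1)+\cO(\ell),\qquad
\nabla\mathsf u^1(x_2)=\Omega U_{\beta_1}+\cO(W_1)+\cO(\ell).
\]
Put $\mathcal L_1=\nabla B(x_1)+\Omega U_{\beta_1}$ and $\mathcal L_2=\nabla(B+\mathsf u^1)(x_2)+\gamma\Omega U_{\beta_2}$. Expand $B$ and $\mathsf u^1$ by Taylor's formula. Composition with $B\in C^7$ is $C^1$ on $\mathbb A^2$, since $C^1(\mathbb T)$ embeds in the Wiener algebra. We obtain
\[
\dot X_j=\mathcal L_jX_j+M_j\big(\gamma_j\Omega L_{M_j}W_j+\mathcal R_j\big),\qquad\mathcal R_j=\cO(W_j^2)+\cO(\ell).
\]
For any $\varpi_j\in\mathbb C$, this equation is satisfied if
\[
\dot M_jw=\mathcal L_jM_jw+M_j(\varpi_j\bar w),\qquad
\dot W_j=\gamma_j\Omega L_{M_j}W_j+\mathcal R_j-\varpi_j(\bar w+\overline{W_j}).
\]
By \eqref{love}, $L_M$ preserves the condition $\widehat W_2^\perp=0$. The second normal mode of $\varpi_j\bar w$ is $\bar\varpi_j/2$. So there is a unique $\varpi_j=\cO(W_j^2)+\cO(\ell)$ for which this condition is preserved. Finally, differentiating $x_2=x_1+\ell M_1y$ gives the equation for $y$. This is \eqref{system}.
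\end{proof}

\end{document}
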